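\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\BB{\mathbb{B}}
\newcommand\ee{\mathbf{e}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Wr{\mathrm{Wr}}
\newcommand\vol{\mathrm{vol}}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{A Fuchsian system of rank 4 in 3 variables\\ and two non-arithmetic lattices in $PU(3,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two non-arithmetic lattices in $PU(3,1)$ are constructed. Each is generated by eight explicit complex reflections. Their adjoint trace fields are $\Q(\sqrt6)$ and $\Q(\sqrt2)$. Hence they are commensurable neither with each other nor with the lattices of Deligne--Mostow and of Deraux, the two examples known so far in complex dimension greater than two. They are monodromy groups of middle convolutions of a pull-back of degree 12 of the Gauss equation attached to the triangle group $(2,3,8)$.
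\end{abstract}

\tableofcontents

\section*{Introduction}

In Part I, we construct a Fuchsian system $V(k_1,k_2)$ of rank 4 in 3 variables $(s,p_1,p_2)$ and compute its monodromy group. Here $1/k_1+1/k_2=1/2$, and we always take
$$(k_1,k_2)=(3,6)\quad{\rm or}\quad(4,4).$$
The solutions are the integrals
$$\iint (y^3-3Ay+2B)^{-5/8}(x-p_1)^{-\mu_1}(x-p_2)^{-\mu_2}\,dx\,dy,\qquad \mu_j=\frac78-\frac1{k_j},$$
where $A$ and $B$ are polynomials in $x$ of degrees 4 and 6 depending on $s$. In Part II, we prove that the monodromy group is a non-arithmetic lattice.

The construction of non-arithmetic lattices in $PU(n,1)$, $n\ge2$, is an old problem. For $n=2$, finitely many commensurability classes have been found (\cite{Mo,DM,DPP1,DPP2,Yu}). For $n\ge3$ there have been only two. One is the Deligne--Mostow lattice with weights $(3,3,3,3,5,7)/12$ (\cite{DM}). The other is a lattice of Couwenberg, Heckman and Looijenga \cite{CHL} attached to the reflection group $G_{29}$. Deraux \cite{De1} proved that it is non-arithmetic and not commensurable with the first, and that the lists of \cite{CHL} contain no further example with $n\ge3$. Both lie in $PU(3,1)$ and have adjoint trace field $\Q(\sqrt3)$. As far as we know, it has remained open whether there is any other non-arithmetic lattice with $n\ge3$. We show that there is.

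Set $\sqrt{-2}=i\sqrt2$, $\sigma=-1+\sqrt{-2}$, and
\begin{equation}\label{S}
S=\begin{pmatrix}1&\sigma&\bar\sigma&-1\\0&1&\sigma&\sqrt{-2}\\0&0&1&1\\0&0&0&1\end{pmatrix},
\qquad H=e^{\pi i/k_2}S+e^{-\pi i/k_2}S^*,
\end{equation}
where $S^*$ is the conjugate transpose. Give $\C^4$ the Hermitian form $\langle v,w\rangle=w^*Hv$. Let $e_1,\dots,e_4$ be the standard basis and $e_i'=H^{-1}e_i$ the dual basis. Define
$$R_iv=v+(e^{2\pi i/k_1}-1)\frac{\langle v,e_i\rangle}{\langle e_i,e_i\rangle}e_i,\qquad
R_i'v=v+(e^{2\pi i/k_2}-1)\frac{\langle v,e_i'\rangle}{\langle e_i',e_i'\rangle}e_i',$$
and let $\Gamma(k_1,k_2)\subset PU(H)$ be the group generated by these eight reflections.

\begin{main}
The form $H$ has signature $(3,1)$, and $\Gamma(3,6)$ and $\Gamma(4,4)$ are non-uniform, non-arithmetic lattices in $PU(3,1)$. Their adjoint trace fields are $\Q(\sqrt6)$ and $\Q(\sqrt2)$, respectively. In particular, $PU(3,1)$ contains at least four commensurability classes of non-arithmetic lattices.
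\end{main}

We obtain no example with $n\ge4$, and no uniform one.

Our use of middle convolution resembles that of Ebisu, Haraoka, Kaneko, Ochiai, Sasaki and Yoshida \cite{E+}. They take a tensor product of Gauss equations, tuned so that its extra singular points disappear, and apply middle convolutions to it; a special convolution lowers the order. The resulting equations are not rigid, but they are still governed by the Gauss equation. We do the same with a pull-back in place of the tensor product. One middle convolution gives $V(k_1,k_2)$. The special one gives a Galois conjugate of the pull-back itself, and this is what makes the monodromy near $p_1=p_2$ discrete.

Several ingredients are borrowed. Pull-backs of our ramification type occur in the work of Doran \cite{Do} and Kitaev \cite{Ki} on the sixth Painlev\'e equation. The passage between systems of rank 2 and groups generated by reflections is used by Boalch \cite{Bo} and by Dettweiler and Reiter \cite{DR2}. The plan of Part II, which is to complete the Schwarz map and show that it is a covering, is that of \cite{DM} and \cite{CHL}. The number $\sigma$ is the parameter $\sigma_1$ of the two-dimensional lattices $\mathcal S(p,\sigma_1)$ of \cite{DPP2,De2}; see Remark \ref{spor}.

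\medskip\noindent
{\it Notation.} We write $\ee(a)=e^{2\pi ia}$ and
$$q=\ee(-1/8),\qquad Q_j=\ee(1/k_j)=q\,\ee(-\mu_j).$$
Note that $\mu_1+\mu_2=5/4$. A section of a flat bundle is regarded as a multi-valued function with values in a fixed vector space. Monodromy is the matrix by which such functions are multiplied, so that $x^a$ has monodromy $\ee(a)$. A {\bf reflection} with multiplier $Q\ne1$ is a diagonalizable map with eigenvalues $Q,1,\dots,1$, and a {\bf root} of it is an eigenvector for $Q$.

\part{A Fuchsian system of rank 4 in 3 variables and its monodromy}

In \S1, a Gauss equation is pulled back to a system $W$ of rank 2.\par\noindent
In \S2, the monodromy of $W$ and of its middle convolutions is expressed by the matrix $S$.\par\noindent
In \S3, the system $V(k_1,k_2)$ is defined, and its monodromy group is identified with $\Gamma(k_1,k_2)$.\par\noindent
\S4 displays how these systems are related.

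\section{A pull-back $W$ of a Gauss equation}

\subsection{The Gauss equation of the triangle group $(2,3,8)$}

Put $\Delta=A^3-B^2$. For $(A,B)\in\C^2$ with $\Delta\ne0$, the integrals of $(y^3-3Ay+2B)^{-5/8}dy$ over two independent twisted cycles form a vector $\Phi(A,B)$. The following facts are classical; they are the case of the weights $(5,5,5,1)/8$ in \cite{DM}.
\begin{itemize}
\item[(G1)] $\Phi$ is holomorphic and nowhere zero, and $\Phi(t^2A,t^3B)=t^{-7/8}\Phi(A,B)$. Its monodromy is defined over $\Z[q]$.
\item[(G2)] The ratio of the components of $\Phi$ is the Schwarz map of the Gauss equation in the variable $A^3/\Delta$ with exponent differences $1/3,1/2,1/8$ at $0,1,\infty$. So the projective monodromy group is the Fuchsian triangle group $(2,3,8)$. Near $A=0$, one of the integrals is $B^{-7/24}$ times a non-zero holomorphic function of $A^3/B^2$.
\item[(G3)] Near a smooth point of $\Delta=0$ we have $\Phi=\Delta^{-1/8}a\,w+b\,w'$, where $w,w'$ is a constant basis and $a,b$ are holomorphic and nowhere zero.
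\item[(G4)] The monodromy preserves a Hermitian form of signature $(1,1)$, and $\|\Phi\|^2:=-\langle\Phi,\Phi\rangle>0$.
\end{itemize}
The eigenvectors $w,w'$ are orthogonal, hence not isotropic. Letting $\Delta\to0$ we find $\langle w,w\rangle<0$. The function $\|\Phi\|^2|\Delta|^{7/24}$ depends only on $A^3/\Delta$ and tends to 0 as $A^3/\Delta\to\infty$. Hence
\begin{equation}\label{bound}
\|\Phi\|^2\le{\rm const}\cdot|\Delta|^{-7/24}.
\end{equation}

\subsection{The polynomials $A$, $B$ and $D$}\label{poly}

With $h=x^2+s$, set
$$A=h^2-24x,\qquad B=h^3-36xh+216,\qquad D=sh^2-4x^3-36sx+108.$$
Expanding, we find
$$A^3-B^2=-432\,D.$$
We regard $D$ as a binary quartic. Its roots are $u_1,\dots,u_4\in\PP^1$, and one of them is $\infty$ exactly when $s=0$. Put $C^\circ=\{s\in\C\mid 4s^3\ne27\}$.

\begin{lmm}\label{cover}
For $s\in C^\circ$ the $u_i$ are distinct, and $A$ and $B$ have no common zero. The pairs consisting of $s\in C^\circ$ and a numbering of the roots form a finite unramified covering of $\C-\{0,1\}$, by the cross-ratio.
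\end{lmm}

\begin{proof}
The classical invariants of $D$ of degrees 2 and 3 are $16s(s^3+54)$ and $64(2s^6-270s^3-729)$. So the discriminant is a non-zero multiple of $(4s^3-27)^3$, and the absolute invariant is
$$J=\frac{4s^3(s^3+54)^3}{27(4s^3-27)^3}=1+\frac{(2s^6-270s^3-729)^2}{27(4s^3-27)^3}.$$
This function has degree 12, and has ramification index $3,2,3$ at every point over $0,1,\infty$. By the Riemann--Hurwitz formula it has no other ramification. Over $\C$ these are also the indices of $J$ as a function of the cross-ratio, and the last assertion follows. A common zero of $A$ and $B$ would be a multiple root of $D$.
\end{proof}

The quartic degenerates in two ways. In each of them we rescale by
\begin{equation}\label{scale}
x=x_0+t\xi,\qquad D=d\cdot D_z(\xi).
\end{equation}
\begin{itemize}
\item[(D1)] Let $4s_0^3=27$. At $s=s_0$, with $x=2s_0^2X/3$, we have $D=\frac{27}4(X-1)^2(9X^2+10X+17)$. Put $s=s_0+z^2$. By the form of the discriminant, two roots differ by a quantity of exact order $z^3$. We take their midpoint as $x_0$, and $t=z^3$, $d=z^6$.
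\item[(D2)] Near $s=\infty$ put $s=-\varepsilon^{-4}$ and $z=\varepsilon^3$. We take $x_0=\varepsilon^{-2}$, $t=\varepsilon$, $d=\varepsilon^{-6}$. Then
$$D_z=-(2\xi+z\xi^2)^2-4(1+z\xi)^3+36(1+z\xi)+108z^2,$$
and $(\varepsilon^2A,\varepsilon^3B)\to(4\xi^2-24,\ 8\xi^3-72\xi)$ as $\varepsilon\to0$.
\end{itemize}
In both cases the coefficients of $D_z$ are holomorphic in $z$, and $D_0$ is a quadratic polynomial with distinct roots.

\begin{rmk}[Symmetry]\label{sym}
Let $\zeta=\ee(1/3)$. The rotation $(x,s)\to(\zeta x,\zeta^2s)$ takes $(A,B,D)$ to $(\zeta A,B,D)$. The substitution $y\to\zeta^2y$ shows that it preserves the system satisfied by $\Phi(A,B)$. In (D2) it acts by $(\xi,\varepsilon)\to(\xi,\zeta\varepsilon)$.
\end{rmk}

\subsection{The system $W$}

From now on $\Phi$ denotes $\Phi(A,B)$ as a function of $x$ and $s\in C^\circ$. At a finite root of $D$, (G3) gives
\begin{equation}\label{atu}
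\Phi=(x-u_i)^{-1/8}a\,w+b\,w'.
\end{equation}
As $x\to\infty$, the point $(A/x^4,B/x^6)$ tends to $(1,1)$, and $\Delta/x^{12}=-432x^{-8}(D/x^4)$. Thus
\begin{equation}\label{atinf}
\Phi=x^{-7/4}\left\{x\,(D/x^4)^{-1/8}a\,w+b\,w'\right\},
\end{equation}
with $a,b$ holomorphic in $(1/x,s)$ and nowhere zero. So for $s\ne0$ the monodromy at infinity is scalar. This is the reason for choosing the exponent difference $1/8$.

We move this scalar to a point $p$: let $W=W_p$ be the local system defined by $(x-p)^{-5/4}\Phi$. It is singular only at $u_1,\dots,u_4$ and $p$. Its monodromy at $p$ is the scalar $q^2$, and at $u_i$ it is a reflection $r_i$ with multiplier $q$.

A {\bf standard system} of loops is given by four disjoint arcs from a base point to the $u_i$, numbered so that the product of the four loops encircles all the $u_i$. For such a system the $r_i$ do not depend on $p$, and
\begin{equation}\label{prod}
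r_1r_2r_3r_4=q^{-2}.
\end{equation}

\section{Monodromy of $W$ and of its middle convolutions}

\subsection{Loops around two singular points}

\begin{lmm}\label{pair}
Take a disc containing exactly two of the $u_i$, and not $p$. The monodromy of $W$ along its boundary has eigenvalues
$$-q\,\ee(\pm1/m),\qquad m\in\{3,4,6\}.$$
For a disjoint disc containing the other two roots, and not $p$, the corresponding number $m'$ satisfies $1/m+1/m'=1/2$. All three values occur. The restriction of $W$ to the disc is irreducible.
\end{lmm}

\begin{proof}
The monodromy is $r_1r_2$ for a suitable standard system. Its determinant is $q^2$, so it suffices to find one eigenvalue. By (\ref{prod}), $\tr r_3r_4=-\tr r_1r_2$. Hence the statement for one disc implies it for the other, with $1/m+1/m'=1/2$.

By Lemma \ref{cover}, we can move $s$ so as to pinch the boundary curve. So we may assume that the disc is $|\xi|<R$ in (D1) or (D2), with $R$ large and $z$ small.

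In (D1), deform the boundary to a small circle around the double root at $s=s_0$. There $A$ vanishes and $B$ has a simple zero. By (G2), one eigenvalue is $\ee(-7/24)=-q\,\ee(1/3)$. Thus $m=3$ and $m'=6$.

In (D2), the point $(\varepsilon^2A/\xi^2,\varepsilon^3B/\xi^3)$ stays near the smooth point $(4,8)$ of $\Delta=0$. By (G1) and (G3), one eigenvalue is $\ee(-7/8)=-q\,\ee(-1/4)$. Thus $m=m'=4$.

If $r_1$ and $r_2$ had a common eigenvector, the ratio of the eigenvalues of $r_1r_2$ would be $1$ or $q^{\pm2}$. But it is $\ee(\pm2/m)$.
\end{proof}

\subsection{Middle convolution of reflections}\label{mc}

For a local system $L$ on a punctured sphere, with inclusion $j$ into $\PP^1$, the {\bf parabolic cohomology} is
$$H^1_{\rm par}(L)=H^1(\PP^1,j_*L)={\rm Im}\left(H^1_c(L)\to H^1(L)\right).$$
If $L$ and its dual have no invariant vector, its dimension is $\sum{\rm rank}(g-1)-2\,{\rm rank}\,L$, where $g$ runs over the local monodromies.

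Let $F$ be a local system on $\C-\{u_1,\dots,u_4\}$ and let $\lambda=\ee(a)\ne1$. The {\bf middle convolution} $MC_\lambda F$ is the local system whose stalk at $p$ is $H^1_{\rm par}(F\otimes(x-p)^a)$ (\cite{Ka}). We use the formula for its monodromy in \cite[\S2 and Theorem 1.1]{DR1}, in the following case.

Suppose that $F$ is irreducible of rank at least 2, and that a standard system acts by reflections $r_i=1+a_i\varphi_i$ with multiplier $q$. Here $a_i$ is a vector and $\varphi_i$ is a linear form. Write
$$\bigl(\varphi_i(a_j)\bigr)_{i,j}=qT-U,\qquad C(Q):=QT-U,$$
with $U$ upper and $T$ lower unitriangular. Let $\rho(Q)$ be the representation on $\C^4/\ker C(Q)$ in which the $i$-th loop acts by
$$1+e_i\cdot(\text{the $i$-th row of }C(Q)).$$
Then {\it $F$ has monodromy $\rho(q)$, and $MC_\lambda F$ is irreducible with monodromy $\rho(\lambda q)$.}

For $i<j$ put $n_{ij}=U_{ij}T_{ji}$. On $\C e_i+\C e_j$, the product of the $i$-th and $j$-th reflections has trace
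\begin{equation}\label{trace}
Q(2-n_{ij}).
\end{equation}
We apply this to $F=W_p$, in a coordinate in which $p=\infty$. By Lemma \ref{pair}, $n_{12}=4\cos^2(\pi/m)\in\{1,2,3\}$.

\subsection{The matrix $S$}

\begin{thm}\label{Smat}
For a suitable standard system and suitable $a_i$, the system $W$ has $U=S$ and $T=S^*$, where $S$ is given in $(\ref{S})$.
\end{thm}

\begin{proof}
Let $i<j<k$, let $l$ be the remaining index, and put $n=n_{ij}+n_{jk}+n_{ik}$. Then
$$\tr r_ir_jr_k=-1+3q-qn+qU_{ij}U_{jk}T_{ki}.$$
By (\ref{prod}), this product is conjugate to $q^{-2}r_l^{-1}$. Since $q^{-1}+q^{-3}+q^{-4}=\sigma$, we get
\begin{equation}\label{triple}
U_{ij}U_{jk}T_{ki}=n-4+\sqrt{-2}.
\end{equation}
As $W$ has rank 2, the principal minor
$$(q-1)^3+q(q-1)n+qU_{ij}U_{jk}T_{ki}-q^2T_{ji}T_{kj}U_{ik}$$
of $C(q)$ vanishes. This gives $T_{ji}T_{kj}U_{ik}=n-4-\sqrt{-2}$. Multiplying by (\ref{triple}), we obtain the Fricke relation
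\begin{equation}\label{fricke}
(n-4)^2+2=n_{ij}n_{jk}n_{ik}.
\end{equation}

Take $s=0$, so that $D=-4(x^3-27)$ and $u_4=\infty$. Let the first three arcs be the segments from $0$ to the cube roots of 27. By Remark \ref{sym}, $n_{12}=n_{23}=n_{13}$. This number lies in $\{1,2,3\}$, so by (\ref{fricke}) it is 3. Lemma \ref{pair} then gives $n_{34}=n_{14}=1$.

Rescale the $a_i$ so that $U_{12}=U_{23}=\sigma$ and $U_{34}=1$. Then $T_{21}=T_{32}=\bar\sigma$ and $T_{43}=1$. Since $\sigma^3=5+\sqrt{-2}$, equation (\ref{triple}) for $(1,2,3)$ gives $T_{31}=\sigma$, so $U_{13}=\bar\sigma$. For $(1,3,4)$ it gives $T_{41}=-1$, so $U_{14}=-1$. For $(2,3,4)$ and $(1,2,4)$ it gives
$$\sigma T_{42}=-\sigma U_{24}=n_{24}+\sqrt{-2}.$$
Thus $n_{24}=-T_{42}^2$ and $(T_{42}-1)(T_{42}+\sqrt{-2})=0$. By (\ref{fricke}), $n_{24}$ is 1 or 2. Hence $T_{42}=-\sqrt{-2}$ and $U_{24}=\sqrt{-2}$.
\end{proof}

Let $\iota$ be the automorphism $q\mapsto q^3$ of $\Q(q)$. It fixes $\sqrt{-2}=-q-q^3$.

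\begin{cor}\label{conj}
The monodromy $\rho(q^3)$ of $MC_{q^2}W$ is the conjugate by $\iota$ of the monodromy $\rho(q)$ of $W$. Moreover
\begin{equation}\label{det}
\det H=-\left(2\sin\frac{2\pi}{k_1}+\sqrt2\right)^2,
\end{equation}
the form $H$ has signature $(3,1)$, and $\rho(Q_1)$ is given by $R_1,\dots,R_4$.
\end{cor}

\begin{proof}
The first assertion holds because $\iota$ fixes $S$ and $S^*$. So both $C(q)$ and $C(q^3)$ have rank 2, and
$$\det C(Q)=(Q-q)^2(Q-q^3)^2=(Q^2+\sqrt{-2}\,Q-1)^2.$$
Since $C(Q_1)=-e^{-\pi i/k_2}H$, we get (\ref{det}) and the last assertion. The lower right $2\times2$ block of $H$ has diagonal entries $2\sin(\pi/k_1)>1$ and off-diagonal entries of modulus 1, so it is positive definite. With (\ref{det}) this gives the signature.
\end{proof}

\section{The system $V(k_1,k_2)$}

\subsection{Definition}

Set
$$M_0=\{(s,p_1,p_2)\in C^\circ\times\PP^1\times\PP^1\mid u_1,\dots,u_4,p_1,p_2\ \text{are distinct}\}.$$
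For a point of $M_0\cap\C^3$, put
$$\chi=(x-p_1)^{-\mu_1}(x-p_2)^{-\mu_2},\qquad \omega=\chi\,\Phi\,dx.$$
Let $L$ be the local system defined by $\chi\Phi$. By (\ref{atinf}), it is singular only at the six points, and $\omega$ is holomorphic elsewhere. The space
$$V=H^1_{\rm par}(L)$$
has dimension 4. It carries the non-degenerate Hermitian form $\frac i2\int\langle\alpha\wedge\beta\rangle$, computed on compactly supported representatives.

Near each puncture, $\omega$ has an $L$-valued primitive tending to 0. So it defines a class in $V$, again denoted by $\omega$. Subtracting the differentials of cut-off primitives and using Stokes' formula, we get
\begin{equation}\label{norm}
\|\omega\|^2:=-\langle\omega,\omega\rangle=\frac i2\int|\chi|^2\|\Phi\|^2\,dx\wedge d\bar x>0.
\end{equation}

The spaces $V$ form a flat bundle, and $\omega$ is a holomorphic section of it. This is the system $V(k_1,k_2)$. Its monodromy preserves the Hermitian form and a $\Z[\ee(1/24)]$-lattice. Near $p_j=\infty$ we replace $x-p_j$ by $1-x/p_j$. This changes $\omega$ by a scalar, so the projective monodromy and the {\bf Schwarz map} $P=[\omega]$ are defined on all of $M_0$.

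A loop in $M_0$ gives a mapping class of the sphere with six punctures, together with a lift to $L$. As $L$ is irreducible, the lift is unique up to a scalar.

\subsection{Cutting the sphere along a curve}\label{cutsec}

Let a simple closed curve $\gamma$ divide the sphere into discs $X_1$ and $X_2$. Regard $X_\nu$ as a sphere with one more puncture, and put $V_\nu=H^1_{\rm par}(L|X_\nu)$. Let $g$ be the monodromy of $L$ along $\gamma=\partial X_1$. By Lemma \ref{pair}, the essential curves are of the following five types.
$$\begin{array}{c|l|l|l}
\text{type}&\text{points in }X_1&\text{eigenvalues of }g&\dim V_1,\ \dim V_2\\ \hline
{\rm(i)}&u,\ u&-q\,\ee(\pm1/m)&0,\ 4\\
{\rm(ii)}&u,\ p_j&Q_j,\ Q_j/q&1,\ 3\\
{\rm(iii)}&p_1,\ p_2&q^2,\ q^2&2,\ 2\\
{\rm(iv)}&u,\ p_1,\ p_2&q^3,\ q^2&2+1,\ 1\\
{\rm(v)}&u,\ u,\ p_1&-Q_1\ee(\pm1/m)&2,\ 2\quad(m\ne k_2)
\end{array}$$
In all cases $g$ has finite order. It has the eigenvalue 1 only in type (v) with $m=k_2$. We call such a curve {\bf cuspidal}; cuspidal curves exist by Lemma \ref{pair}. In types (ii), (iii) and (iv), $L|X_1$ is a sum of two systems of rank 1, and $V_1$ splits accordingly.

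\begin{lmm}\label{cut}
$(1)$ If $\gamma$ is not cuspidal, then $V$ is the orthogonal sum of $V_1$ and $V_2$, and a power of the Dehn twist about $\gamma$ acts trivially.

$(2)$ In types {\rm(ii), (iii), (iv)}, the twist rotating $X_1$ once acts trivially on $V_2$, and on each summand of $V_1$ by the corresponding eigenvalue of $g$.

$(3)$ In type {\rm(i)}, a mapping class supported in $X_1$ which lifts to $L$ acts on $V$ by a scalar.

$(4)$ If $\gamma$ is cuspidal, a power of the twist acts by a unipotent map $\tau$ with ${\rm rank}(\tau-1)=1$.
\end{lmm}

\begin{proof}
Neither $L|X_\nu$ nor its dual has an invariant vector. So the Mayer--Vietoris sequence reads
$$0\to H^0(\gamma,L)\to V\to H^1(X_1,j_*L)\oplus H^1(X_2,j_*L)\to H^1(\gamma,L)\to0.$$
If $g$ has no eigenvalue 1, then $L$ has no cohomology on $\gamma$. Hence $V=V_1\oplus V_2$, and the classes of $V_\nu$ are represented by forms supported in $X_\nu$. If $g^n=1$, the $n$-th power of the twist has a lift which is the identity outside an annulus around $\gamma$. This proves (1).

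In (2), the lift of the twist which is the identity over $X_2$ acts over $X_1$, on each summand of $L$, by the eigenvalue of $g$. In (3), we have $V=V_2$, and the lift is a scalar on the irreducible system $L|X_2$.

In (4), let $\tau$ be the action of the $n$-th power of the twist. Then $\tau-1$ is the composite
$$V\to H^1(\gamma,L)\to H^0(\gamma,L)\to V,$$
where the middle map is $\pm(1+g+\dots+g^{n-1})$, from the coinvariants of $g$ to its invariants. That map is an isomorphism of lines, the first map is surjective, and the last is injective.
\end{proof}

\subsection{The monodromy group of $V(k_1,k_2)$}

\begin{thm}\label{mono}
There is an isometry $V\cong(\C^4,H)$ under which the projective monodromy group of $V(k_1,k_2)$ on $M_0$ is $\Gamma(k_1,k_2)$. The Schwarz map takes its values in the ball $\BB\subset\PP(V)$ of negative lines.
\end{thm}

\begin{proof}
We have $L=W_{p_2}\otimes\{(x-p_1)/(x-p_2)\}^{-\mu_1}$. So, as a function of $p_1$ and up to scalars, $V$ is $MC_{\ee(-\mu_1)}W_{p_2}$. By \S\ref{mc} and Corollary \ref{conj}, the loops of $p_1$ around the $u_i$ act by the $R_i$, and they act irreducibly. Hence the form on $V$ is a real multiple of $H$.

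To find the sign, note that the root $e_1$ spans $V_1$ for a curve of type (ii). This is the cohomology of the subsystem of rank 1 spanned by $w$. Placing its punctures at $0,1,\infty$, we can represent $e_1$ by the square integrable form
$$w\cdot\overline{x^{1/8-1}(x-1)^{\mu_1-1}dx}.$$
This form is anti-holomorphic and $\langle w,w\rangle<0$, so $e_1$ is positive. Thus the multiple is positive, and we can scale it to 1. By (\ref{norm}), $P$ takes values in $\BB$.

The group $\pi_1(M_0)$ is generated by the fundamental group of a fibre of $M_0\to C^\circ$ and by meridians of the divisors $s=s_0$. The meridians act trivially by Lemma \ref{cut} (3). Prolong the standard arcs from $p_1$ to the $u_i$ into four disjoint arcs from $p_1$ to $p_2$. The group of the fibre is generated by the loops of $p_1$ and of $p_2$ around the $u_i$ along these arcs.

By Lemma \ref{cut} (2), the loop of $p_2$ around $u_i$ acts as a reflection with multiplier $Q_2$. Its root is supported near the arc from $u_i$ to $p_2$, so it is orthogonal to $e_j$ for $j\ne i$. Thus this reflection is $R_i'$.
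\end{proof}

\section{Table of the systems}

$$\begin{array}{ccccc}
&&\text{Gauss equation }(\frac13,\frac12,\frac18)&&\\[2mm]
&&\downarrow\rlap{\ \text{pull-back by }$A^3/\Delta$}&&\\[2mm]
V=\rho(Q_1)&\xleftarrow{\ MC_{\ee(-\mu_1)}\ }&W=\rho(q)&\xrightarrow{\ MC_{q^2}\ }&W^\iota=\rho(q^3)\\[1mm]
\text{rank }4&&\text{rank }2&&\text{rank }2
\end{array}$$
We shall see in \S\ref{disc} that, along $p_1=p_2$, the system $V$ splits into $W$ and $W^\iota$ up to scalars.

\part{The Schwarz map of $V(k_1,k_2)$ and the two lattices}

In \S5, the Schwarz map $P$ is extended over the non-cuspidal boundary.\par\noindent
In \S6, the Wronskian is computed. It follows that $P$ is a local isomorphism outside the divisors of types (iii), (iv) and (v).\par\noindent
In \S7, these divisors are shown to be contracted, with compact fibres.\par\noindent
\S8 proves that $\Gamma(k_1,k_2)$ is a lattice.\par\noindent
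\S9 gives the trace fields and completes the proof of the Main Theorem.

\section{Extension of the Schwarz map}

\subsection{The space $N$}\label{N}

Let $M$ be the orbifold quotient of $M_0$ by the rotation $(s,p_1,p_2)\to(\zeta^2s,\zeta p_1,\zeta p_2)$. Let $M_{0,6}$ be the moduli space of six points on $\PP^1$, with $S_4$ permuting the $u_i$. By Lemma \ref{cover}, $M$ is a finite unramified covering of the orbifold $M_{0,6}/S_4$. So $\Pi=\pi_1(M)$ has finite index in the mapping class group.

By Remark \ref{sym}, the projective monodromy extends to $\Pi$, and $P$ is equivariant. Let $\Gamma\subset PU(H)$ be the image of $\Pi$. It contains $\Gamma(k_1,k_2)$ with index at most 3. Let $\widehat M\to M$ be the covering with group $\Gamma$. The map $P$ is single-valued on $\widehat M$.

Let $\overline M_{0,6}$ be the compactification by stable curves, and $\overline M$ the normalization of $\overline M_{0,6}/S_4$ in $M$. Each boundary divisor of $\overline M$ has the type of the curve which is pinched along it. The local fundamental group at a boundary point is generated, up to finite index, by powers of commuting Dehn twists. By Lemma \ref{cut} (1), its image in $\Gamma$ is finite unless the point lies on a cuspidal divisor.

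By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma'$ of finite index. On the normalization of $\overline M$ in $\widehat M/\Gamma'$, the local monodromy is trivial outside the cuspidal divisors. So the covering $\widehat M\to\widehat M/\Gamma'$ extends there without ramification. We obtain a connected normal space $N\supset\widehat M$ on which $\Gamma$ acts properly discontinuously, with
$$N/\Gamma=\overline M-\{\text{cuspidal divisors}\}.$$
The boundary of $\overline M_{0,6}$ has normal crossings. Hence $N$ is locally the quotient of a polydisc by a finite group, and the local branches of its boundary are images of coordinate hyperplanes. By Riemann's extension theorem and the maximum principle, $P$ extends to an equivariant holomorphic map
$$P:N\to\BB.$$

Comparing the partitions of the six points, we also note the following.
\begin{itemize}
\item[$(*)$] Two non-isotopic curves of types (iii), (iv) or (v) can be disjoint only if one is of type (iii) and the other is of type (iv).
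\end{itemize}
In particular, the cuspidal divisors meet neither each other nor any other divisor of these three types.

\subsection{Local coordinates}\label{coord}

At a generic point of a divisor of type (i), (ii) or (iii), the space $N$ is smooth, and the divisor is $z=0$ for the following coordinate $z$.
$$\begin{array}{c|c|l}
\text{case}&\text{type}&\\ \hline
1&{\rm(ii)}&D(p_j)=z^{k_j}\\
2&{\rm(i)}&s=s_0+z,\ \text{with coordinates }(z,p_1,p_2)\\
3&{\rm(i)}&{\rm(D1)}\text{ and }p_j=x_0+t\pi_j,\ \text{with coordinates }(z,\pi_1,\pi_2)\\
4&{\rm(i)}&{\rm(D2)}\text{ and }p_j=x_0+t\pi_j,\ \text{with coordinates }(z,\pi_1,\pi_2)\\
5&{\rm(iii)}&p_1-p_2=z^4
\end{array}$$
Indeed, in cases 1 and 5 the monodromy has order $k_j$ and $4$, by Lemma \ref{cut} (2).

Along a divisor of type (i), the quartic degenerates and $p_1,p_2$ lie on the same component of the limit curve. Cases 2 and 3 are the two choices of the component at $s=s_0$. Case 4 covers both choices at $s=\infty$, which are exchanged by $\varepsilon\to i\varepsilon$. Near a generic point, each of these parametrizations of $M$ is injective for $z\ne0$; in case 4 we use Remark \ref{sym}. Each extends to $z=0$ with finite fibres, so it is a chart of the normal space $\overline M$. By Lemma \ref{cut} (3), it is also a chart of $N$.

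\section{The Wronskian}

On $M_0\cap\C^3$, put
$$\Wr=\det\left(\omega,\ \partial_s\omega,\ \partial_{p_1}\omega,\ \partial_{p_2}\omega\right).$$
Its modulus is single-valued. Up to a constant, the volume form of $\BB$ pulls back by $P$ to
\begin{equation}\label{vol}
\vol=|\Wr|^2\,\|\omega\|^{-8}\,|ds\wedge dp_1\wedge dp_2|^2.
\end{equation}

\begin{thm}\label{wr}
The function
$$\Theta=|\Wr|\cdot|D(p_1)|^{1-1/k_1}\,|D(p_2)|^{1-1/k_2}\,|p_1-p_2|^{3/2}$$
is a positive constant.
\end{thm}

We prepare two lemmas.

\subsection{The Wronskian is not zero}

\begin{lmm}\label{torelli}
$\Wr\ne0$ if $s\ne0$.
\end{lmm}

\begin{proof}
A linear relation among the four classes means that
$$\chi\,(c\,\partial_s\Phi+f\Phi)\,dx=d(\chi\Psi),\qquad f=c_0+\frac{c_1}{x-p_1}+\frac{c_2}{x-p_2},$$
where $\chi\Psi$ is an $L$-valued holomorphic function on the punctured sphere. We integrate the left-hand side locally.
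\begin{itemize}
\item At $p_j$, the vector $\Psi$ is holomorphic, and $\Psi(p_j)$ is a multiple of $\Phi(p_j)$.
\item At $u_i$, it has the form (\ref{atu}) with holomorphic coefficients, which may vanish.
\item At infinity, $\chi\Psi$ is holomorphic, so $\Psi=O(x^{5/4})$.
\end{itemize}
Hence $D^{1/8}\det(\Phi,\Psi)$ is a single-valued entire function vanishing at $p_1$ and $p_2$. By (\ref{atinf}) it is $O(x^{1/2-3/4+5/4})=O(x)$. So it is zero, and $\Psi=v\Phi$. By (\ref{atu}) and (\ref{atinf}), $v$ is a polynomial of degree at most 2.

Now $c\,\partial_s\Phi-v\,\partial_x\Phi$ is a multiple of $\Phi$. By (G2), the vector field $c\,\partial_s-v\,\partial_x$ kills $A^3/\Delta$. If $c\ne0$, then $du_i/ds=-v(u_i)/c$ for all $i$. As $v\,\partial_x$ is an infinitesimal projective transformation, the cross-ratio is stationary, contrary to Lemma \ref{cover}. So $c=0$. Then $v=0$ and $f=0$.
\end{proof}

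\subsection{Estimates along the boundary}

\begin{lmm}\label{est}
Let $d\lambda$ be the Lebesgue measure in the coordinates of \S$\ref{coord}$. Near a generic point of $z=0$ there is $c>0$ such that
$$\vol\ge c\,\Theta^2d\lambda\quad\text{in cases $1$--$4$},\qquad \vol\ge c\,\Theta^2|z|^2d\lambda\quad\text{in case }5.$$
\end{lmm}

\begin{proof}
By (\ref{bound}) and (\ref{norm}), $\|\omega\|^2$ is at most a constant times
$$I=\frac i2\int|D|^{-7/24}\,|x-p_1|^{-2\mu_1}|x-p_2|^{-2\mu_2}\,dx\wedge d\bar x.$$
By H\"older's inequality, such an integral stays bounded in a collision of points whose exponents have sum greater than $-2$.

\smallskip\noindent
\underline{Cases 1 and 2}: The sums are $-7/24-2\mu_j\ge-41/24$ and $-7/12$. So $I$ is bounded. The claim follows from (\ref{vol}), since in case 1 the form $D(p_j)^{1/k_j-1}dD(p_j)$ equals $k_j\,dz$.

\smallskip\noindent
\underline{Case 5}: As $2\mu_j<2$ and $2\mu_1+2\mu_2=5/2$, rescaling gives $I=O(|p_1-p_2|^{-1/2})$. So $\vol/\Theta^2$ is bounded below by a multiple of
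$$|p_1-p_2|^{-3+2}\,|ds\wedge dp_1\wedge dp_2|^2={\rm const}\cdot|z|^{-4+6}d\lambda.$$

\noindent
\underline{Cases 3 and 4}: The substitution (\ref{scale}) gives $I=|d|^{-7/24}|t|^{-1/2}I'$, where $I'$ is the same integral formed with $D_z(\xi)$, $\pi_1$ and $\pi_2$. As $z\to0$, the only collision is that of two roots of $D_z$ with $\xi=\infty$. In the coordinate $1/\xi$ the exponent at that point is $7/6+5/2-4=-1/3$. The sum is $-1/3-7/12>-2$, so $I'$ is bounded. Therefore $\|\omega\|^{-8}\ge c\,|d|^{7/6}|t|^2$.

Since $1/k_1+1/k_2=1/2$, the quantity $|\Wr|^2$ is comparable to $\Theta^2|d|^{-3}|t|^{-3}$. Hence
$$\vol\ge c\,\Theta^2\,|d|^{-11/6}|t|^3\,|ds\wedge d\pi_1\wedge d\pi_2|^2.$$
In case 3, $|d|^{-11/6}|t|^3|ds|^2=|z|^{-2}|2z\,dz|^2$. In case 4 it is $|\varepsilon|^{14}|4\varepsilon^{-5}d\varepsilon|^2$. Both are constant multiples of $|dz|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{wr}}

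Since $P$ is holomorphic on $N$, the ratio $\vol/d\lambda$ is bounded in all five cases. In case 5, $P$ maps the divisor into the fixed set of the twist, which has dimension at most 1 by Lemma \ref{cut} (2). So the Jacobian vanishes on the divisor, and $\vol/d\lambda=O(|z|^2)$. By Lemma \ref{est}, $\Theta$ is bounded in all five cases.

The function $\log\Theta$ is plurisubharmonic on $M_0\cap\C^3$. The complement of this set in $\C^3$ consists of the hypersurfaces of cases 1, 2 and 5, and $\log\Theta$ is bounded above near their generic points. So it extends to a plurisubharmonic function on $\C^3$.

Let $s\ne0$ and $p_1\to\infty$. Then $\omega=p_1^{-\mu_1}\omega'$, with $\omega'$ holomorphic in $1/p_1$. So $\Wr=-p_1^{-4\mu_1-2}\,\Wr'$, where $\Wr'$ is the Wronskian of $\omega'$ in $(s,1/p_1,p_2)$. Since
$$-4\mu_1-2+4(1-1/k_1)+3/2=0,$$
the function $\Theta$ is comparable to $|\Wr'|$, and so is bounded. A subharmonic function on $\C$ which is bounded above is constant. Hence $\Theta$ does not depend on $p_1$, and in the same way not on $p_2$. By case 4 it is bounded as $s\to\infty$, so it is constant. By Lemma \ref{torelli} it is not zero. \qed

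\begin{cor}\label{etale}
At every point of $N$ which lies on no divisor of type {\rm(iii), (iv)} or {\rm(v)}, the map $P$ is a local isomorphism.
\end{cor}

\begin{proof}
By the theorem and its proof, the Jacobian does not vanish on $M_0\cap\C^3$, nor at the generic points of $p_j=\infty$. By Lemma \ref{est}, it does not vanish at the generic points of the divisors of types (i) and (ii). So the assertion holds in codimension 1.

At any point in question, $N$ is locally $\C^3/G$ with $G$ finite. By Chevalley's theorem we may assume that $G$ contains no reflection. The Jacobian of $\C^3\to\C^3/G\to\BB$ has no zero in codimension 1, hence no zero at all. So this map is locally injective, $G$ is trivial, and $P$ is a local isomorphism.
\end{proof}

\section{The divisors of types (iii), (iv) and (v)}

Let $Y$ be an irreducible boundary divisor of $N$ of one of these types, and $\gamma$ the corresponding curve, which is not cuspidal. The stabilizer $\Gamma_Y$ of $Y$ is the image of the stabilizer of $\gamma$ in $\Pi$. By $(*)$, the image of $Y$ in $\overline M$ meets no cuspidal divisor. So $Y/\Gamma_Y$ is compact.

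\subsection{The stabilizer is discrete}\label{disc}

\begin{prp}\label{stab}
$\Gamma_Y$ is a discrete subgroup of $PU(H)$.
\end{prp}

\begin{proof}
Passing to a subgroup of finite index, we consider only pure mapping classes in $\pi_1(M_0)$, and we lift their images to the linear monodromy group. They preserve the summands of $V$ listed in \S\ref{cutsec}. These summands are non-degenerate and are defined over $K=\Q(\ee(1/24))$.

The determinant on a summand is an algebraic integer of modulus 1 in the cyclotomic field $K$. By Kronecker's theorem it is one of the finitely many roots of unity in $K$. So it suffices to show that the image in the product of the groups $PGL_2(\C)$ of the two-dimensional summands is discrete. We use the fact that a finitely generated discrete subgroup of a Lie group with finite centralizer has a discrete normalizer.

\smallskip\noindent
\underline{Type (iii)}: Regard $X_1$ as a small disc around a point $p$. The motions of this disc around the $u_i$, together with the twist, generate a normal subgroup. The space $V_1$ is the tensor product of the fibre of the pulled-back Gauss system at $p$ with a line. So these motions act on it projectively by $\rho(q)$.

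On the other hand, $V_2=H^1_{\rm par}(W_p)$. For a fixed point $p_0$ we have $W_p=W_{p_0}\otimes\{(x-p)/(x-p_0)\}^{-5/4}$. So, as a function of $p$ and up to scalars, $V_2$ is $MC_{q^2}W_{p_0}$. By Corollary \ref{conj}, the image of the normal subgroup is
$$\{(g,g^\iota)\mid g\in G_W\}\subset PGL(V_1)\times PGL(V_2),$$
where $G_W$ is the projective monodromy group of $W$.

By (G2), $G_W$ lies in the triangle group $(2,3,8)$, so this image is discrete. By Lemma \ref{pair} with $m=4$, $G_W$ contains the triangle group $(2,8,8)$, so the centralizer of the image is trivial.

\smallskip\noindent
\underline{Type (iv)}: The two-dimensional summand is the cohomology of a system of rank 1 with four punctures and weights $(1/8,\mu_1,\mu_2,5/8)$, whose sum is 2. The image is the projective monodromy group of the Gauss equation with exponent differences
$$1-\tfrac18-\mu_1=\tfrac1{k_1},\qquad 1-\tfrac18-\mu_2=\tfrac1{k_2},\qquad 1-\tfrac18-\tfrac58=\tfrac14.$$
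This is the Fuchsian triangle group $(k_1,k_2,4)$.

\smallskip\noindent
\underline{Type (v)}: The motions of $p_1$ inside $X_1$ form a normal subgroup. It acts on $V_1$ through two reflections with multiplier $Q_1$. By (\ref{trace}), applied to a standard system adapted to $\gamma$, their product has trace $-2Q_1\cos(2\pi/m)$.

These are the traces for the triangle with angles $\pi/k_1,\pi/k_1,2\pi/m$, which is the union of two triangles with angles $\pi/2,\pi/k_1,\pi/m$. As $\gamma$ is not cuspidal, $1/k_1+1/m\ne1/2$. So the two reflections act irreducibly, and are determined up to conjugacy by these traces. Projectively they generate a subgroup of index at most 2 in the triangle group $(2,k_1,m)$. This subgroup is finite and irreducible, or cocompact Fuchsian. Its normalizer is finite in the first case and discrete in the second.

The same argument applies to $V_2$, with $p_2$, $k_2$ and $m'$.
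\end{proof}

\subsection{The fibres of $P$}

\begin{prp}\label{fibre}
The restriction $P|Y$ has rank at most $1$. Every connected component of a fibre of $P:N\to\BB$ is compact.
\end{prp}

\begin{proof}
In type (iii), the bound on the rank was seen in the proof of Theorem \ref{wr}.

In types (iv) and (v), the image of $Y$ in $\overline M$ is, up to finite coverings, the product of the compactified moduli curves of $X_1$ and $X_2$. For one of the two sides $X_\nu$, the elements of $\Pi$ supported in $X_\nu$ have finite image in $\Gamma$. In type (iv) this side is $X_2$, because these elements act by scalars on all three summands, and the determinants take finitely many values. In type (v) we have
$$\left(\frac1{k_1}+\frac1m\right)+\left(\frac1{k_2}+\frac1{m'}\right)=1,$$
so one of the two triangle groups above is finite, and we take that side.

Therefore $Y$ is fibred by compact connected curves, along which only the moduli of $X_\nu$ vary. Since $\BB$ is a bounded domain, $P$ is constant on each of them. This proves the first assertion.

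As $\Gamma_Y$ is discrete and $Y/\Gamma_Y$ is compact, the map $P|Y$ is proper. By Corollary \ref{etale}, a component $Z$ of a fibre of $P$ is either a point or lies in the union of the divisors $Y$. It remains to see that $Z$ lies in a single one.

By $(*)$ and the local description of $N$, two of the divisors can meet only if one, $Y$, is of type (iii) and the other, $Y'$, is of type (iv). The group $\Gamma_{Y'}$ is infinite and discrete, so it fixes no point of $\BB$. Hence $P|Y'$ is not constant, and the components of its fibres are exactly the compact curves found above. The intersection $Y\cap Y'$ is a union of such curves, because $p_1=p_2$ is a condition on the moduli of $X_1$ only. So, near a point of $Y\cap Y'$, the fibre of $P$ through that point lies in $Y$. Thus $Z\cap Y$ is open and closed in $Z$, and $Z\subset Y$ whenever $Z$ meets $Y$.
\end{proof}

\section{$\Gamma(k_1,k_2)$ is a lattice}

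\begin{thm}\label{lattice}
$\Gamma$ is a non-uniform lattice in $PU(H)$, and hence so is $\Gamma(k_1,k_2)$.
\end{thm}

\subsection{Contraction of the fibres}

Let $Z$ be a component of the fibre over $o\in\BB$. As $Z$ is compact, it has arbitrarily small connected neighbourhoods $\Omega$ such that $P:\Omega\to\BB'$ is proper, where $\BB'$ is a small ball around $o$.

By Proposition \ref{fibre}, the divisors $Y\cap\Omega$ are mapped onto an analytic set $E\subset\BB'$ of dimension at most 1. By Corollary \ref{etale}, the map $\Omega-P^{-1}(E)\to\BB'-E$ is a finite unramified covering. Its source is connected because $\Omega$ is normal, and its target is simply connected. So it is an isomorphism. By Zariski's connectedness theorem, all fibres of $\Omega\to\BB'$ are connected.

Let $X$ be the set of connected components of the fibres of $P$. We have shown that $X$ is a connected complex manifold with the balls $\BB'$ as charts, that $N\to X$ is proper, and that $P$ induces a local isomorphism $X\to\BB$. We give $X$ the metric pulled back from $\BB$. The group $\Gamma$ acts on $X$ properly discontinuously by isometries.

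\subsection{The cusps}

\begin{lmm}\label{complete}
$X$ is complete.
\end{lmm}

\begin{proof}
By $(*)$, the cuspidal divisors have small disjoint compact tubular neighbourhoods in $\overline M$ which meet no contracted divisor. With the cuspidal divisors removed, their union is a subset $\mathcal U$ of $X/\Gamma$ whose complement is relatively compact.

On each component of the preimage of $\mathcal U$, a fixed power of the twist about the pinched curve acts by a map $\tau$ as in Lemma \ref{cut} (4). Being unitary, it has the form
$$\tau v=v+i\kappa\langle v,\eta\rangle\eta,\qquad \langle\eta,\eta\rangle=0,\quad \kappa\in\mathbb R-\{0\}.$$
Put $\beta([v])=|\kappa|\,|\langle v,\eta\rangle|^2/|\langle v,v\rangle|$. Then $\log\beta$ is a multiple of a Busemann function on $\BB$, so it is Lipschitz. With the distance normalized by $\cosh^2{\rm dist}([v],[v'])=|\langle v,v'\rangle|^2/(\langle v,v\rangle\langle v',v'\rangle)$, we have
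$$\sinh{\rm dist}([v],\tau[v])=\beta([v]).$$

The stabilizer of the component commutes with $\tau$. So $\beta\circ P$ descends to a positive continuous function on $\mathcal U$. The Poincar\'e length of a small circle in a punctured disc tends to 0. By the Schwarz lemma, $\beta\circ P$ therefore tends to 0 at the cuspidal divisors.

Choose $c$ greater than the maximum of $-\log\beta\circ P$ on the compact boundary of $\mathcal U$. The function $\max(c,-\log\beta\circ P)$, extended by the constant $c$, is a proper Lipschitz function on $X/\Gamma$. So a Cauchy sequence in $X$ has relatively compact image in $X/\Gamma$. Over a compact subset of $X/\Gamma$, the balls in $X$ of some fixed radius are relatively compact. Hence the sequence converges.
\end{proof}

\subsection{Proof of Theorem \ref{lattice}}

By Lemma \ref{complete}, the local isometry $X\to\BB$ is a covering. As $\BB$ is simply connected, it is an isomorphism. So $\Gamma$ acts properly discontinuously on $\BB$, and is discrete.

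The volume of $\BB/\Gamma$ is a constant multiple of $\int_M\vol$. Up to finite coverings, $M$ is covered by finitely many products of discs and punctured discs, and these still cover $M$ after being shrunk slightly. On each of them, by the Schwarz lemma, $\vol$ is bounded by a constant times the Poincar\'e volume form, which is integrable near the punctures. So the volume is finite.

Finally, $\Gamma$ contains the unipotent element $\tau\ne1$, so it is not uniform. \qed

\section{Trace fields and non-arithmeticity}

The {\bf adjoint trace field} of a lattice in $PU(H)$ is generated by the numbers $\tr{\rm Ad}\,g=|\tr g|^2-1$. We use two facts from \cite[\S12]{DM} (see also \cite{Mo,De1}). This field is an invariant of the commensurability class. If $H$ and the lattice are defined over a cyclotomic field and the lattice is arithmetic, then every automorphism of that field which is non-trivial on the adjoint trace field takes $H$ to a definite form.

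\begin{prp}\label{field}
The adjoint trace fields of $\Gamma(3,6)$ and $\Gamma(4,4)$ are $\Q(\sqrt6)$ and $\Q(\sqrt2)$. Neither lattice is arithmetic.
\end{prp}

\begin{proof}
The matrix $H$ is proportional to $Q_1S^*-S$, and $Q_2=-\overline{Q_1}$. So the $R_i$ and $R_i'$ have entries in $\Q(\sqrt{-2},Q_1)$. The adjoint trace field lies in the real subfield of this field, which is $\Q(\sqrt6)$ for $k_1=3$ and $\Q(\sqrt2)$ for $k_1=4$. Conversely,
$$\tr R_1R_2R_3=4+3(Q_1-1)-9Q_1+Q_1\sigma^3=1+Q_1\sigma,$$
and
$$|1+Q_1\sigma|^2=\begin{cases}5-\sqrt6&(k_1=3),\\ 4-2\sqrt2&(k_1=4).\end{cases}$$
This determines the fields.

The automorphism $\ee(1/24)\mapsto\ee(13/24)$ fixes $\sqrt3$ and changes the sign of $\sqrt2$. So it is non-trivial on both fields. By (\ref{det}), it takes $H$ to a Hermitian matrix of size 4 with determinant
$$-\left(2\sin\frac{2\pi}{k_1}-\sqrt2\right)^2<0,$$
which is not definite.
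\end{proof}

The two earlier examples have adjoint trace field $\Q(\sqrt3)$ and are not commensurable with each other (\cite{De1}). So Corollary \ref{conj}, Theorem \ref{lattice} and Proposition \ref{field} prove the Main Theorem.

\begin{rmk}\label{spor}
The reflections $R_1,R_2,R_3$ preserve the mirror of $R_4'$, which is spanned by $e_1,e_2,e_3$. On it they have $n_{12}=n_{23}=n_{13}=|\sigma|^2$ and $U_{12}U_{23}T_{31}=\sigma^3$. These are the invariants of the standard reflections of the sporadic triangle group $\mathcal S(k_1,\sigma_1)$, as written in \cite[\S3.1]{De2}. The groups $\mathcal S(p,\sigma_1)$ are known to be non-arithmetic lattices in $PU(2,1)$ for $p=3,4,6$ (\cite{DPP2,De2}), and these are exactly the integers which occur in solutions of $1/k_1+1/k_2=1/2$. We did not use that result.
\end{rmk}

\end{document}
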